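\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\var}[1]{\langle #1\rangle}

\title{Undecidability of Krohn--Rhodes Complexity\\ for Finite Semigroups and Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Krohn--Rhodes complexity of a finite semigroup counts the group factors that cannot be avoided in a wreath product decomposition into groups and aperiodic semigroups. We prove that it is not computable. For every $k\geqslant 2$, the halting problem reduces to telling complexity $1$ from complexity $k$. Thus every positive level of the hierarchy is undecidable, and complexity cannot even be approximated. This contradicts the decidability theorems in two preprints of Margolis, Rhodes and Schilling, and shows that the lower bound of Henckell, Rhodes and Steinberg is not sharp. The proof combines flows with a recursive compression of systems of Horn clauses on automata.
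\end{abstract}

\section{Introduction}

We prove that no algorithm computes the Krohn--Rhodes complexity of a finite semigroup, and that none decides whether it equals $1$. This answers in the negative a question that goes back to Krohn and Rhodes~\cite{KR68}. General references for the subject are \cite{Eilenberg} and \cite[Chapter 4]{qtheory}. Apart from free monoids, the semigroups below are finite, and they act on the right.

A semigroup is \emph{aperiodic} if it has no non-trivial subgroup. We write $S\prec T$, and say that $S$ \emph{divides} $T$, if $S$ is a homomorphic image of a subsemigroup of $T$.

\begin{theorem}[Krohn--Rhodes \cite{KR65}]
For every finite semigroup $S$ there are groups $G_i$ and aperiodic semigroups $A_i$ such that
\begin{equation}\label{eq:KR}
S\prec A_k\wr G_k\wr A_{k-1}\wr\cdots\wr A_1\wr G_1\wr A_0 .
\end{equation}
\end{theorem}

\begin{definition}
The \emph{complexity} $Sc$ of $S$ is the least $k$ for which a division \eqref{eq:KR} exists.
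\end{definition}

Complexity does not increase under division and does not change when an identity is adjoined. The complexity of a direct product is the maximum of the complexities of its factors. Whether $Sc=0$ can be read off from the multiplication table. Our main theorem shows that no two positive levels can be told apart.

\begin{theorem}\label{thm:main}
{\bf Undecidability of Complexity.} There is an algorithm which, given a Turing machine $\Theta$ and an integer $k\geqslant2$, produces the multiplication table of a finite monoid $S$ such that
\[
Sc=\begin{cases}1&\text{if $\Theta$ halts on the empty input,}\\ k&\text{otherwise.}\end{cases}
\]
\end{theorem}

\begin{corollary}\label{cor:levels}
For each $k\geqslant1$, the class of semigroups of complexity at most $k$ is a complete recursively enumerable set, and hence undecidable. If $1\leqslant j<k$, no decidable class contains all semigroups of complexity $j$ and none of complexity $k$.
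\end{corollary}

\begin{proof}
One can search through all divisions \eqref{eq:KR}, and Theorem~\ref{thm:main} for $k+1$ gives completeness. For the second statement, take the direct product of $S$ with a fixed semigroup of complexity $j$.
\end{proof}

Margolis, Rhodes and Schilling state in \cite{MRS1} that complexity $1$ is decidable, and in \cite{MRS2}, which builds on \cite{MRS1}, that every level is decidable. Theorem~\ref{thm:main} refutes both statements. We use no result from either paper. Because of this conflict we prove everything we need about flows directly. Beyond basic facts on wreath products and Turing machines, we rely on three published results, stated as Theorems~\ref{thm:FLC}, \ref{thm:tri} and~\ref{thm:FO}.

Section~\ref{sec:bounds} discusses earlier work and the consequences for bounds to complexity. Section~\ref{sec:tools} collects the tools, and Section~\ref{sec:outline} outlines the proof. Sections~\ref{sec:compress} and~\ref{sec:semigroups} carry it out.

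\section{Upper and Lower Bounds to Complexity}\label{sec:bounds}

\subsection{Upper Bounds}

Complexity is computable for unions of groups \cite{KR68} and for semigroups with at most two non-zero $\mathcal J$-classes \cite{Tilson73}. Several computable upper bounds hold in general; see \cite[Chapter 4]{qtheory}. Our upper bounds come from the following result.

\begin{theorem}[Fundamental Lemma of Complexity \cite{Rhodes68,Eilenberg,qtheory}]\label{thm:FLC}
If a surjective morphism $S\to T$ is one-to-one on each subgroup of $S$, then $Sc=Tc$.
\end{theorem}

\subsection{Lower Bounds}

Computable lower bounds were given by Rhodes and Tilson \cite{RT72} and improved by Henckell, Rhodes and Steinberg \cite{HRS}. We need one explicit family of large complexity.

\begin{theorem}[Kambites \cite{Kambites}]\label{thm:tri}
For $n\geqslant2$, the monoid of all upper triangular $n\times n$ matrices over a finite field has complexity $n-1$.
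\end{theorem}

It was known that a semidirect product of decidable pseudovarieties can be undecidable \cite{Rhodes99}. Theorem~\ref{thm:main} shows that this happens with aperiodic semigroups and groups alone. It also limits every effective bound.

\begin{corollary}
Every computable upper bound to complexity is unbounded on the semigroups of complexity $1$. For every $k$, every computable lower bound takes a value at most $1$ on some semigroup of complexity $k$.
\end{corollary}

\begin{proof}
Otherwise the bound would separate complexity $1$ from some complexity $k\geqslant2$.
\end{proof}

According to \cite[Theorem 5.1]{MRS1}, a group mapping semigroup has complexity $1$ as soon as its right letter mapping image has complexity at most $1$ and it passes the effective test of \cite{HRS}. The standard reduction to group mapping images would then decide complexity $1$. Hence some semigroup satisfies both conditions and has complexity $2$.

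For the reader who wishes to compare, the procedure of \cite[Sections 6.6--6.8]{MRS1} extends a flow one strong component at a time, and justifies each extension on the straightline automaton of one word. We find no argument there that the requirements of different continuations can be met together. Our construction depends on interactions of this kind.

\section{Tools Used for the Proof of Undecidability of Complexity}\label{sec:tools}

\subsection{Automata and Definable Functions}

An \emph{automaton} over a finite alphabet $\Sigma$ is a non-empty finite set $Q$ on which each letter acts as a partial function. It is \emph{complete} if these functions are total. Adding a sink makes it complete without changing its transition monoid. We write $Qc$ for the complexity of this monoid.

A state $q$ is \emph{periodic} for a word $u$ if $qu^i=q$ for some $i\geqslant1$. Thus $Q$ is aperiodic exactly when every word fixes its periodic states. Note that a word whose image has at most one state fixes its periodic states.

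\begin{lemma}\label{lem:crit}
Let $Q$ be an automaton and $\chi\colon\Sigma^*\to T$ a morphism to a finite monoid. Suppose that every word $u$ with $\chi(u)$ idempotent fixes its periodic states in $Q$. Then $Qc\leqslant Tc$.
\end{lemma}

\begin{proof}
Let $S$ be the monoid of $Q$ and $U$ the image of $\Sigma^*$ in $S\times T$. If an element of a subgroup of $U$ has an idempotent second coordinate, then its first coordinate is a group element that fixes its periodic states, and so is idempotent too. Hence $U\to T$ is one-to-one on subgroups. Theorem~\ref{thm:FLC} gives $Sc\leqslant Uc\leqslant Tc$.
\end{proof}

A \emph{cascade} of a monoid $G$ over a complete automaton $R$ is an automaton on $G\times R$ of the form $(g,r)a=(g\,\gamma(r,a),ra)$, where $\gamma\colon R\times\Sigma\to G$.

Suppose that $Qc\leqslant j+1$. Then there are a complete automaton $R$ with $Rc\leqslant j$, a cascade of a group $G$ over $R$, a cascade of an aperiodic monoid $A$ over $G\times R$, and a state $s_0\in A\times G\times R$ such that
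\begin{equation}\label{eq:cascade}
s_0u=s_0v\quad\Longrightarrow\quad u\text{ and }v\text{ act equally on }Q .
\end{equation}
Indeed, lift the letters to the wreath product in \eqref{eq:KR}, and run one copy of the resulting automaton from each of its states. The product of these copies has the required form.

A function from $\Sigma^*$ to a finite set is \emph{definable} if each of its fibers is defined by a first-order sentence using the order on positions and the letter predicates.

\begin{theorem}[Sch\"utzenberger \cite{Sch}, McNaughton--Papert \cite{MP}]\label{thm:FO}
A function $F$ from $\Sigma^*$ to a finite set is definable if and only if there are a complete aperiodic automaton $Q$ and a state $q_0$ such that $F(w)$ depends only on $q_0w$.
\end{theorem}

We use freely that formulas can be relativized. Thus one may select positions of a word by a formula, label them by formulas, and apply a definable function to the sequence of labels. The result is definable.

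\subsection{Flows}

The following notion is that of \cite{HRS}, without the cross-section condition. The lemmas of this subsection and the next are variants of the two halves of Rhodes' Presentation Lemma \cite{AHNR}, \cite[Section 4.14]{qtheory}.

\begin{definition}
A \emph{flow} on an automaton $P$ over a complete automaton $R$ assigns to each $r\in R$ a set $Y_r\subseteq P$ and an equivalence relation $\sim_r$ on $Y_r$. For every letter $a$ we require:
\begin{enumerate}
\item[(F1)] $Y_ra\subseteq Y_{ra}$;
\item[(F2)] if $y,y'\in Y_r$ and $ya,y'a$ are defined, then $y\sim_ry'$ if and only if $ya\sim_{ra}y'a$.
\end{enumerate}
The flow is \emph{non-empty} if some $Y_r$ is non-empty.
\end{definition}

Both conditions extend from letters to words. If $P$ is strongly connected and the flow is non-empty, then the sets $Y_r$ cover $P$.

\begin{lemma}\label{lem:flow}
Suppose that $P$ has a flow over $R$ whose sets cover $P$. There is a morphism $\psi$ from $\Sigma^*$ to a monoid of complexity at most $Rc+1$ with this property: if $\psi(u)$ is idempotent and $y$ is periodic for $u$, then $y\sim_r yu$ for some $r$.
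\end{lemma}

\begin{proof}
Number the classes of each $\sim_r$ by elements of $\{1,\dots,s\}$. By (F2), a letter $a$ induces a partial injection from the classes at $r$ to those at $ra$. Extend it to a permutation of $\{1,\dots,s\}$. This defines an action of $\Sigma^*$ on $\{1,\dots,s\}\times R$. Let $\psi$ be its transition morphism, whose image has complexity at most $Rc+1$.

Let $\psi(u)$ be idempotent, let $y=yu^i\in Y_{r_0}$, and put $r=r_0u$. Then $ru=r$ and $y\in Y_r$. The permutation attached to $u$ at $r$ is idempotent, so it is the identity. Hence $y\sim_r yu$.
\end{proof}

If the flow is given only for a subalphabet, we extend $\psi$ by sending the other letters to $1$.

\subsection{Opaque Automata}

Let $m\geqslant2$. A \emph{$\Z_m$-automaton} is a strongly connected automaton $P=\Z_m\times B$ whose letters commute with the translations of $\Z_m$, together with a point $b_0\in B$. The letters then act on the \emph{base} $B$. The sets $\Z_m\times\{b\}$ are the \emph{fibers}.

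A \emph{loop} is a word $u$ with $b_0u=b_0$. Its \emph{value} is the $h\in\Z_m$ such that $(0,b_0)u=(h,b_0)$. A flow on $P$ is \emph{invariant} if all $Y_r$ and $\sim_r$ are invariant under $\Z_m$.

\begin{definition}
A $\Z_m$-automaton is \emph{$j$-opaque} if, for every automaton $Q$ over its alphabet with $Qc\leqslant j$, there are a loop $w$ and a loop $u$ of value $1$ such that $wu$ and $w$ act equally on $Q$.
\end{definition}

The words $wu$ and $w$ act differently on $P$ itself. So a $j$-opaque automaton has complexity greater than $j$.

\begin{lemma}\label{lem:opaque}
Let $P$ be a $\Z_m$-automaton. Suppose that every non-empty invariant flow on $P$ over an automaton $R$ with $Rc\leqslant j$ satisfies $(0,b_0)\sim_r(1,b_0)$ for some $r$. Then $P$ is $(j+1)$-opaque.
\end{lemma}

\begin{proof}
Let $Qc\leqslant j+1$, and take $A,G,R$ and $s_0=(a_0,g_0,r_0)$ as in \eqref{eq:cascade}. In the product automaton $B\times R$, choose a strong component $C$ that is reachable from $(b_0,r_0)$ and that no transition leaves. Put
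\[
Y_r=\Z_m\times\{b:(b,r)\in C\}.
\]
Consider the subautomaton of $P\times G\times R$ formed by all $(y,g,r)$ with $y\in Y_r$. Every edge of $C$ lies on a closed path, and a power of that path acts trivially on the two group coordinates. So every edge of the subautomaton lies on a closed path, and its connected components are strongly connected.

Let $y\sim_ry'$ mean that $(y,g,r)$ and $(y',g,r)$ lie in one component. This does not depend on $g$, since left multiplication in $G$ is an automorphism. A letter takes these two states to states with equal $G$- and $R$-coordinates, so (F2) holds. We have obtained a non-empty invariant flow. Hence $(0,b_0)\sim_r(1,b_0)$ for some $r$.

Choose a word $w$ taking $(b_0,r_0)$ to $(b_0,r)$, and write $(g_0,r_0)w=(g,r)$. Choose a word $u$ taking $((0,b_0),g,r)$ to $((1,b_0),g,r)$. Both are loops, and $u$ has value $1$ and fixes $(g,r)$. Above $(g,r)$ it multiplies by a fixed element of $A$. Thus $s_0wu^{N}u=s_0wu^N$ for large $N$, and the loops $wu^N$ and $u$ are as required.
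\end{proof}

\subsection{Horn Systems}

Let $V$ be a finite set of \emph{variables} containing two special variables $\top$ and $\bot$, and let $V'$ be a primed copy. The elements of $V\cup V'$ are \emph{literals}. A \emph{clause} has the form $a_1\wedge\dots\wedge a_s\to a$, where $s\geqslant1$ and the $a_i$ and $a$ are literals.

A set of literals is a \emph{model} of a set of clauses if it is closed under them. The empty set and the set of all literals are models, and so is any intersection of models.

\begin{definition}
A \emph{Horn system} $\cH$ consists of $V$, a non-empty finite alphabet $X$, and a set of clauses $C_x$ for each $x\in X$. A \emph{solution} is a complete automaton $Q$ over $X$ with a labeling $f\colon Q\to2^V$ such that, for all $q$ and $x$,
\[
\top\in f(q),\qquad \bot\notin f(q),\qquad f(q)\cup f(qx)'\text{ is a model of }C_x .
\]
The \emph{complexity} and the \emph{order} of a solution are those of the transition monoid of $Q$.
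\end{definition}

By Theorem~\ref{thm:FO}, an aperiodic solution exists if and only if there is a definable function $F\colon X^*\to2^V$ satisfying the same conditions with $F(w)$ and $F(wx)$ in place of $f(q)$ and $f(qx)$. We call $\cH$ \emph{ternary} if every clause has at most three premises. By repeating premises we may then assume there are exactly three.

\section{Outline of the Proof for Undecidability of Complexity}\label{sec:outline}

Theorem~\ref{thm:main} follows from two independent results.

\begin{theorem}\label{thm:horn}
Given a Turing machine $\Theta$ and $k\geqslant1$, one can compute a Horn system that has an aperiodic solution if $\Theta$ halts, and no solution of complexity at most $k$ otherwise.
\end{theorem}

\begin{theorem}\label{thm:real}
Given a Horn system $\cH$ and $j\geqslant0$, one can compute an automaton $P$ such that $Pc=1$ if $\cH$ has an aperiodic solution, and $Pc=j+1$ if $\cH$ has no solution of complexity less than $j$.
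\end{theorem}

Indeed, apply Theorem~\ref{thm:real} with $j=k-1$ to the system of Theorem~\ref{thm:horn}, and let $S$ be the transition monoid of $P$. Here are the steps.
\begin{enumerate}
\item We compress a system with $2^n$ variables to one with $O(n)$ variables, for fixed $k$. A state of the small system can store the name of a variable of the large one. The \emph{set} of states reached by a word then describes a whole assignment. A violated clause allows one of these states to be eliminated, and there are only finitely many of them.
\item We build a sequence of systems in which each is a compression of the next, until $\Theta$ halts. If it halts, a solution passes back to the first system. If it does not, a solution of the first system starts an infinite descent.
\item We represent a variable by a pair of points, which are equivalent in a flow when the variable is true. Clauses are enforced by the subgroup lattice of a cyclic group.
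\end{enumerate}

Eliminating a finite population one member at a time is an idea from population control \cite{BDGGG}; see also \cite{HIK}. Step 2 is the recursive compression method of fixed-point tilings \cite{DRS} and of $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}, described abstractly in \cite{Marks}. Using a cyclic permutation to force many points into one set of a flow is familiar from the Tall Fork \cite[Section 4.14]{qtheory} and from \cite{MR26}.

\section{Compression of Horn Systems}\label{sec:compress}

In this section we prove Theorem~\ref{thm:horn}. Fix $k\geqslant1$, and let $D=\mathbb F_2^{\,k+2}$ and $d_0=(1,0,\dots,0)$. Let $\Delta$ consist of the identity map of $D$, the maps that set one coordinate to $0$, and the maps that add coordinate $h$ to coordinate $j$, for $h<j$. These generate the upper triangular matrices. So $D$ is an automaton over $\Delta$ with $Dc=k+1$, by Theorem~\ref{thm:tri}. Every vector is reachable from $d_0$.

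\subsection{Betting}

Let $J$ be a non-empty finite set and $Y$ the set of its non-empty subsets. Think of a player who bets on an element of $J$, then sees some $y\in Y$, and wins if the element lies in $y$. We show that an aperiodic player can keep track of $D$ for as long as all bets are lost.

\begin{lemma}\label{lem:parity}
There is an aperiodic automaton $P$ over $Y$, with a state $p_0$, a function $\pi\colon P\to\Z_2$ and sets $\beta(p)\subseteq J$ of size at most $1$, such that $\pi(p_0)=0$, every transition changes $\pi$, and $py$ is defined whenever $y\cap\beta(p)=\emptyset$.
\end{lemma}

\begin{proof}
We construct such automata with $|\beta(p)|\leqslant2^s$, by downward induction on $s$. If $2^s\geqslant|J|$, take one state, $\beta=J$, and no transitions.

Suppose that $P$ works for $s+1$. For $w\in Y^*$ let $\lambda(w)=p_0v$, where $v$ is the longest suffix of $w$ for which $p_0v$ is defined. The function $\lambda$ is definable, and
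\begin{equation}\label{eq:oldest}
\lambda(wy)=\lambda(w)y\quad\text{whenever $\lambda(w)y$ is defined.}
\end{equation}
Let $R$ be a complete aperiodic automaton that computes $\lambda$ from a state $r_0$, with all states reachable from $r_0$. We regard $\lambda$ as a function on $R$. Write $\beta(\lambda(r))$ as the union of two sets $\beta(r,0)$ and $\beta(r,1)$ of size at most $2^s$. On $R\times\Z_2$, with initial state $(r_0,0)$, put
\[
\pi(r,\epsilon)=\epsilon,\qquad (r,\epsilon)y=(ry,\epsilon+1)\quad\text{if }y\cap\beta(r,\epsilon)=\emptyset,
\]
and leave all other transitions undefined.

Only aperiodicity needs proof. Suppose that $(r,\epsilon)$ is periodic for $u$ but not fixed. Since $R$ is aperiodic, $ru=r$. Hence $|u|$ is odd and $u$ exchanges $(r,0)$ and $(r,1)$. Both states can read $u$, so each letter of $u$ avoids both halves of the current set $\beta(\lambda(\cdot))$. By \eqref{eq:oldest}, $\lambda(r)u=\lambda(ru)=\lambda(r)$. This is a closed path of odd length in $P$, which is impossible.
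\end{proof}

A \emph{history} is a word $\delta_1y_1\delta_2\cdots y_{n-1}\delta_n$ with $\delta_i\in\Delta$ and $y_i\in Y$.

\begin{lemma}\label{lem:bet}
There are definable functions $\mathrm{bet}$ and $\mathrm{state}$ on histories, with values in $J$ and $D$, such that if $\mathrm{bet}(\delta_1y_1\cdots\delta_i)\notin y_i$ for all $i<n$, then
\[
\mathrm{state}(\delta_1y_1\cdots\delta_n)=d_0\delta_1\cdots\delta_n .
\]
\end{lemma}

\begin{proof}
We define coordinate $j$ of $\mathrm{state}$ by induction on $j$. Call an index $i$ a \emph{$j$-flip} if $\delta_i$ adds some coordinate $h<j$ to coordinate $j$, and coordinate $h$ of $\mathrm{state}(\delta_1y_1\cdots\delta_i)$ is $1$.

Given a history ending in $\delta_n$, let $i_1<\dots<i_l<n$ be the $j$-flips before $n$ that follow the last letter setting coordinate $j$ to $0$, or all $j$-flips before $n$ if there is no such letter. In the automaton of Lemma~\ref{lem:parity}, let $p=p_0y_{i_1}\cdots y_{i_l}$, or $p=p_0$ if this is undefined. Start with $0$ if coordinate $j$ has been set to $0$, and with coordinate $j$ of $d_0$ otherwise. Add $\pi(p)$, and add $1$ if $n$ is a $j$-flip. The result is coordinate $j$ of $\mathrm{state}$.

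If $n$ is a $j$-flip and $\beta(p)\ne\emptyset$, let $\mathrm{bet}$ be the element of $\beta(p)$. An index is a $j$-flip for at most one $j$, so there is no conflict. In all other cases let $\mathrm{bet}$ be a fixed element of $J$.

These functions are definable by relativization. If all earlier bets are lost, each run $p_0y_{i_1}\cdots y_{i_l}$ is defined, so $\pi(p)\equiv l\pmod2$. By induction on $j$, every coordinate is then correct.
\end{proof}

\subsection{The Compressed System}

Let $\cH$ be a ternary system over $X=\{0,1,2\}$ with $V\subseteq\{0,1\}^n$. We write its clauses as $\tau\to a$, where $\tau=(a_1,a_2,a_3)$ is a triple of literals.

A \emph{register} for strings of length $s$ is a set of variables $r_{i,\epsilon}$ with $1\leqslant i\leqslant s$ and $\epsilon\in\{0,1\}$. The \emph{name} of a string $\epsilon_1\cdots\epsilon_s$ is the set $\{r_{i,\epsilon_i}:1\leqslant i\leqslant s\}$. No name contains another.

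The variables of the \emph{compressed system} $\cK$ are:
\begin{itemize}
\item its own $\top$ and $\bot$, and two variables $\Omega$ (``released'') and $z$ (``live'');
\item marks $m_1,m_2,m_3$, guards $g_x$ for $x\in X$, and a variable $\var d$ for each $d\in D$;
\item an \emph{old} and a \emph{new} register for elements of $V$, and a third register for triples of literals.
\end{itemize}
For $v\in V\setminus\{\top\}$, let $N(v)$ be the name of $v$ in the old register and $N(v')$ its name in the new register. Put $N(\top)=N(\top')=\{\Omega\}$. Let $N(\tau)$ be the name of $\tau$ in the third register. The arguments of $N$ always refer to $\cH$.

The letters of $\cK$ are the \emph{steps} $x\in X$, the \emph{closing letters} $\delta\in\Delta$, a \emph{start letter} $\sigma$, and two kinds of \emph{challenges}. There is a challenge $[x,\tau,a]$ for each clause $\tau\to a$ of $C_x$, and a challenge $[x,\tau,i]$ for each $x$, each triple $\tau$ and each $i\in\{1,2,3\}$.

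The clauses are listed below. A set of variables stands for its conjunction, and a conjunction in a conclusion stands for several clauses.
\[
\begin{array}{l|l}
\text{every letter}& m_1\wedge m_2\wedge m_3\to\Omega,\qquad \var d\wedge\var e\to\Omega\quad(d\ne e)\\[2pt]
\text{steps and challenges}& z'\to z,\qquad \var d\to\var d'\\[2pt]
\text{step }x&\Omega'\to\Omega,\qquad \top\to g_x',\qquad r^{\rm new}_{i,\epsilon}\leftrightarrow (r^{\rm old}_{i,\epsilon})'\\[2pt]
[x,\tau,a]&\Omega'\to z\wedge N(\tau),\qquad g_x\wedge z'\wedge N(a)\to\Omega\\[2pt]
[x,\tau,i]&\Omega'\to z\wedge N(a_i),\qquad g_x\wedge z'\wedge N(\tau)\to m_i\\[2pt]
\text{closing letter }\delta&\Omega'\to z\wedge N(\bot'),\qquad \var d\to\var{d\delta}'\\[2pt]
\sigma&\Omega'\to\bot,\qquad \top\to\var{d_0}'
\end{array}
\]
The name that $\Omega'$ implies at a challenge or closing letter is the \emph{target} of that letter. The clause containing $g_x$ at a challenge is its \emph{threat}.

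\begin{proposition}\label{prop:sound}
If $\cK$ has a solution of complexity at most $k$, then $\cH$ has a solution of complexity at most $k$ and of strictly smaller order.
\end{proposition}

\begin{proof}
Let $(Q,f)$ be the solution, and let $P=\{q:\Omega\notin f(q)\}$. Choose $q_0\in Q\sigma$. Then $q_0\in P$ and $\var{d_0}\in f(q_0)$. The label of a state in $P$ contains at most one variable $\var d$.

Call a word $w$ of steps and challenges \emph{safe} if $Pw\subseteq P$. The empty word is safe, and appending a step preserves safety. Put $A(w)=\{q\in P:z\in f(qw)\}$. Because of the clauses $z'\to z$, this set can only shrink when a step or challenge is appended. Fix a safe $w$ with $|A(w)|$ minimal. Then
\begin{equation}\label{eq:min}
A(wu)=A(w)\quad\text{whenever $wu$ is safe.}
\end{equation}
For $v\in X^*$ let $P_v=A(w)wv$. By \eqref{eq:min}, this is the set of states in $Pwv$ whose label contains $z$. Say that a name is \emph{held at $v$} if it is contained in $f(q)$ for some $q\in P_v$. The clauses for $\Omega'$ give the following fact.
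\begin{equation}\label{eq:target}
\text{If the target of a letter $\ell$ is not held at $v$, then $Pwv\ell\subseteq P$.}
\end{equation}
Define
\[
F(v)=\{b\in V: N(b')\text{ is not held at }v\}.
\]
By the step clauses, $N(b)$ is held at $vx$ exactly when $N(b')$ is held at $v$. So a literal $a$ belongs to $F(v)\cup F(vx)'$ exactly when $N(a)$ is not held at $vx$. We check that $F$ satisfies the conditions for a solution. Clearly $\top\in F(v)$.

Suppose that $\bot\in F(v)$. By \eqref{eq:target}, each word $wv\delta$ with $\delta\in\Delta$ maps $P$ into itself. Consider the states reachable from $q_0$ by products of these words. Each has exactly one $\var d$ in its label, and $wv\delta$ changes it to $\var{d\delta}$. Thus $D$ is a quotient of this automaton, and $k+1=Dc\leqslant Qc$. This is a contradiction.

Now let $\tau\to a$ be a clause of $C_x$, and suppose that none of $N(a_1),N(a_2),N(a_3)$ is held at $vx$. Every state of $P_{vx}$ has $g_x$ in its label. By \eqref{eq:target} and \eqref{eq:min}, each challenge $[x,\tau,i]$ takes all of $P_{vx}$ to states whose label contains $z$. If some $q\in P_{vx}$ had $N(\tau)\subseteq f(q)$, the three threats would put $m_1,m_2,m_3$ in $f(q)$, and hence $\Omega$. So $N(\tau)$ is not held at $vx$.

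Therefore $[x,\tau,a]$ also takes all of $P_{vx}$ to states whose label contains $z$. Its threat shows that $N(a)$ is not held at $vx$. This verifies the clause.

The sets $P_v$ form a complete automaton over $X$, and $F(v)$ depends only on $P_v$. We thus have a solution of $\cH$. Its monoid is a quotient of the submonoid generated by the steps in the monoid of $Q$.

This submonoid is proper. Its elements take $q_0$ to states of $P$ whose label contains $\var{d_0}$, whereas a closing letter with $d_0\delta\neq d_0$ takes $q_0$ to a state whose label contains $\var{d_0\delta}$.
\end{proof}

\begin{proposition}\label{prop:complete}
If $\cH$ has an aperiodic solution, then so does $\cK$.
\end{proposition}

\begin{proof}
Let $F\colon X^*\to2^V$ be a definable solution of $\cH$. A \emph{block} is a word of steps and challenges. A \emph{token} is an element of $V$ or a triple of literals. Let $J$ be the set of tokens.

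\emph{The data of a token.} At a given point in a block, let $v$ be the longest word of steps ending at that point. Each token holds a set of variables of $\cK$, as follows.
\begin{itemize}
\item A token $b\in V$ holds $N(b')$ if $b\notin F(v)$. It also holds $N(b)$ if $v=v_0x$ and $b\notin F(v_0)$.
\item A token $\tau$ holds nothing unless $v=v_0x$ and some entry of $\tau$ lies outside $F(v_0)\cup F(v)'$. In that case it holds $N(\tau)$ and the marks $m_i$ for which $a_i\in F(v_0)\cup F(v)'$.
\end{itemize}
These data respect the register clauses of the steps. No token holds $\Omega$ or all three marks.

Each token is \emph{live} at the start of the block. A live token \emph{wins} at a challenge or closing letter if it holds the target just before that letter. A live token \emph{dies} at a challenge if its data violate the threat when $z'$ is true. Here $g_x$ is true exactly when the preceding letter is the step $x$. After winning or dying, a token is no longer live.

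A token cannot win and die at the same challenge. Of the two names in the challenge, one can be held only by a token in $V$ and the other only by a triple.

\emph{Some token wins in every block followed by a closing letter.} Suppose that no token wins at a challenge. If some token dies, consider the first challenge where this happens. All tokens are live just before it, and it follows the step $x$.

If the challenge is $[x,\tau,a]$, the dying token holds $N(a)$, so $a\notin F(v_0)\cup F(v)'$. Since $F$ satisfies the clause $\tau\to a$, some entry of $\tau$ also lies outside this set, and the token $\tau$ wins. If the challenge is $[x,\tau,i]$, the dying token is $\tau$ and lacks $m_i$. Then $a_i$ lies outside this set, and the token of the variable underlying $a_i$ wins.

Both cases contradict the assumption. Hence all tokens are live at the end of the block, and the token $\bot$ wins at the closing letter.

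The \emph{type} of a block is the set of tokens that win in it or at a following closing letter. It is non-empty and does not depend on which closing letter follows. The data, status and type are definable.

\emph{The solution.} After its last $\sigma$, an input word has the form $w_1\delta_2w_2\cdots\delta_nw_n$ with blocks $w_i$. Let $\delta_1$ be the identity and let $y_i$ be the type of $w_i$. In block $w_i$ we follow the token $\mathrm{bet}(\delta_1y_1\cdots\delta_i)$ of Lemma~\ref{lem:bet}.

If the input contains no $\sigma$, or if a token we followed has won since the last $\sigma$, we use the \emph{full} label, consisting of all variables except $\bot$. Otherwise the label consists of
\begin{itemize}
\item $\top$, and $\var d$ for $d=\mathrm{state}(\delta_1y_1\cdots\delta_n)$;
\item $g_x$, if the last letter is the step $x$;
\item the data of the token being followed, and $z$ if that token is live.
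\end{itemize}
This labeling is definable.

The clauses common to all letters hold for every label, and those of $\sigma$ hold by construction. A transition between full labels satisfies all its clauses. At a transition into the full label, the token is live and holds the target, and we saw that it satisfies the threat.

At the remaining transitions $\Omega'$ is false. The threats hold by the rule for dying. The clauses for $\var d$ hold by Lemma~\ref{lem:bet}, since all completed bets since the last $\sigma$ have been lost. The other clauses are immediate.
\end{proof}

We need $\cK$ to have at most two premises in each clause. Replace each longer clause $a_1\wedge\dots\wedge a_s\to a$ by
\[
a_1\wedge a_2\to h_2',\quad h_2'\wedge a_3\to h_3',\quad\dots,\quad h_{s-1}'\wedge a_s\to a,
\]
with auxiliary variables $h_i$. Each letter has at most two long clauses. We give these separate auxiliary variables, and reuse the same variables for all letters.

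A solution of the new system restricts to one of the old system on the same automaton. Conversely, a definable solution extends definably: make $h_i$ true when the first $i$ premises held at the last transition. So both propositions remain true. From now on $\cK$ denotes the modified system. It has $O(n)+2^{k+2}$ variables, and its letters can be coded by $O(n+k)$ bits.

\subsection{Spelling Out the Letters}

We next return to the alphabet $\{0,1,2\}$. Let $M$ be a one-tape Turing machine, $p$ an input word, and $n\geqslant1$. Put $t=2^{\lfloor n/4\rfloor}$. Let $U$ be a set of $n^2$ variables including $\top$ and $\bot$, and number the $8n^6$ clauses with two premises over $U\cup U'$. We assume that $8n^6<t$ and $|p|+n^2<t$.

Let $\cL$ be a system with variables $U$, alphabet $\{0,1\}^{n^2}$, and two premises in each clause. We say that $(M,p)$ \emph{presents} $\cL$ if, on each input $py$ with $y\in\{0,1\}^{n^2}$, the machine halts within $t$ steps and leaves $1$ in cell $i$ exactly when clause number $i$ belongs to the letter $y$. The head starts and ends in cell $0$, and the input begins in cell $1$. The cells occupied by $y$ form the \emph{window}.

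We define a ternary system $\cI(M,p,n)$ over $\{0,1,2\}$, whether or not $(M,p)$ presents anything. Its variables are those of $U$ and the triples $[i,j,\gamma]$ with $0\leqslant i,j\leqslant t$. Such a triple means that cell $j$ has content $\gamma$ at time $i$, where the content includes the state of $M$ if the head is in that cell. The clauses are:
\begin{enumerate}
\item For every letter, $\top\to[0,j,\gamma]$ for each cell $j$ outside the window, where $\gamma$ is its initial content. Also the local rules
\[
[i,j-1,\gamma_1]\wedge[i,j,\gamma_2]\wedge[i,j+1,\gamma_3]\to[i+1,j,\gamma]
\]
given by the transition table of $M$. At $j=0$ and $j=t$ the missing neighbor is omitted. A halted configuration is repeated.
\item For a letter $\epsilon\in\{0,1\}$, the clauses $v\leftrightarrow v'$ for $v\in U$. Also $[0,j+1,\gamma]\to[0,j,\gamma]'$ for consecutive cells of the window and $\gamma\in\{0,1\}$, and $\top\to[0,j,\epsilon]'$ for the last cell $j$ of the window.
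\item For the letter $2$ and each $i$, the clause $[t,i,1]\wedge a\wedge b\to e$, where $a\wedge b\to e$ is clause number $i$.
\end{enumerate}

\begin{lemma}\label{lem:spell}
Suppose that $(M,p)$ presents $\cL$. If $\cL$ has an aperiodic solution, so does $\cI(M,p,n)$. Every solution of $\cI(M,p,n)$ gives a solution of $\cL$ whose monoid is a submonoid of the original one.
\end{lemma}

\begin{proof}
Let $F$ be a definable solution of $\cL$. For $w\in\{0,1,2\}^*$ let $y(w)$ consist of the last $n^2$ bits of $w$, ignoring the letter $2$ and padding on the left with zeros. Label $w$ by the variables that describe the computation on $py(w)$, together with $F(y_1\cdots y_s)$, where $y_i$ is the value of $y(\cdot)$ at the $i$-th occurrence of $2$ in $w$. This is a definable solution.

Conversely, take a solution $(Q,f)$ of $\cI(M,p,n)$ and read a word $y\in\{0,1\}^{n^2}$ from any state. The part of the label in $U$ does not change. The final label contains all variables describing the computation on $py$, and perhaps others. Reading $2$ then enforces every clause of $y$. So we obtain a solution of $\cL$ by letting $y$ act as the word $y2$ and intersecting the labels with $U$.
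\end{proof}

\subsection{The Recursion}

\begin{proof}[Proof of Theorem~\ref{thm:horn}]
When $n$ is large compared with the description of $M$, the system $\cI(M,p,n)$ has at most $2^n$ variables. We number them lexicographically by strings of length $n$. From the three lists above, we can test whether a given clause belongs to a given letter in time polynomial in $n$, $|p|$ and the description of $M$. The test consults the transition table of $M$ but does not run $M$.

Let $p(M,n)$ be a code for $(M,\Theta,k,n)$, with $n$ in unary. For large $n$, define a system $\cL(M,n)$ with $n^2$ variables and alphabet $\{0,1\}^{n^2}$ as follows.
\begin{itemize}
\item If $\Theta$ halts within $n$ steps, it has no clauses.
\item Otherwise it is the compressed system of $\cI(M,p(M,n+1),n+1)$. We add unused variables to reach $n^2$, code the letters by strings of length $n^2$, and treat all remaining strings as copies of $\sigma$.
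\end{itemize}
The padding does not affect Propositions~\ref{prop:sound} and~\ref{prop:complete}.

The clauses of one letter of $\cL(M,n)$ can be computed in polynomial time. We simulate $\Theta$ for $n$ steps, decode the letter, make at most one membership test as above, and copy the clauses from the table for $\cK$. Hence there is a single polynomial-time one-tape machine $M_0$, independent of $M,\Theta,k,n$, which on input $p(M,n)y$ writes out the clauses of $y$ in $\cL(M,n)$ in the format required for a presentation. It halts without output if $n$ is too small for the codes to fit.

Now take $M=M_0$, and put
\[
\cI_n=\cI(M_0,p(M_0,n),n),\qquad\cL_n=\cL(M_0,n).
\]
The running time of $M_0$ is bounded by a fixed polynomial, while $t$ grows exponentially. So we can compute $n_0$ from $\Theta$ and $k$ such that, for all $n\geqslant n_0$, the size conditions hold and $(M_0,p(M_0,n))$ presents $\cL_n$. The required system is $\cI_{n_0}$.

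Suppose that $\Theta$ halts. For large $n$, the system $\cL_n$ has the one-state solution with label $\{\top\}$, so $\cI_n$ has an aperiodic solution by Lemma~\ref{lem:spell}. If $n\geqslant n_0$ and $\cI_{n+1}$ has an aperiodic solution, then so does $\cL_n$, either trivially or by Proposition~\ref{prop:complete}. Hence so does $\cI_n$. By downward induction we reach $\cI_{n_0}$.

Suppose that $\Theta$ does not halt. By Lemma~\ref{lem:spell} and Proposition~\ref{prop:sound}, a solution of $\cI_n$ of complexity at most $k$ gives such a solution of $\cI_{n+1}$ of strictly smaller order. This cannot go on forever, so $\cI_{n_0}$ has no such solution.
\end{proof}

\section{From Horn Systems to Semigroups}\label{sec:semigroups}

In this section we prove Theorem~\ref{thm:real}. Fix a Horn system $\cH$ with variables $V$ and alphabet $X$.

\subsection{The Construction}

We define $\Z_m$-automata $P_j(m)$ for all $m\geqslant2$ by recursion on $j$. The automaton $P_0(m)$ is $\Z_m$ with one letter, which adds $1$. Suppose that the automata of level $j$ are defined, and fix $m$.

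For $x\in X$, choose a prime $p>2|V|$ and a prime $p_W$ for each model $W$ of $C_x$. These primes are to be distinct and not to divide $m$. Let $n_x$ be their product, so that
\[
\Z_{n_x}\cong\Z_p\times\Gamma_x,\qquad \Gamma_x=\prod_W\Z_{p_W}.
\]
For the literals $a$, choose distinct elements $t_a$ of the factor $\Z_p$. Let $\alpha_a\in\Gamma_x$ have $W$-coordinate $0$ if $a\in W$, and $1$ otherwise. We suppress the dependence on $x$. Since the empty set is a model, $\alpha_a\ne0$. Hence the elements $t_a$ and $t_a+\alpha_a$ are all distinct. For a subgroup $\Lambda$ of $\Z_{n_x}$ put
\[
\Lambda^\sharp=\{a:\alpha_a\in\Lambda\}.
\]

\begin{lemma}\label{lem:subgroups}
Each $\Lambda^\sharp$ is a model of $C_x$. Every model is $\Lambda^\sharp$ for some subgroup $\Lambda\leqslant\Gamma_x$.
\end{lemma}

\begin{proof}
A subgroup is a product of some of the prime factors. So $\Lambda^\sharp$ is the intersection of the models $W$ with $\Z_{p_W}\not\leqslant\Lambda$. To obtain a given $W$, take the product of all factors of $\Gamma_x$ except $\Z_{p_W}$.
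\end{proof}

Let $P^x$ be a copy of $P_j(n_x)$, with base point $b_x$. We take these copies to have disjoint state sets and disjoint alphabets. The base of $P_{j+1}(m)$ is
\[
B=(V\times\{0,1\})\ \sqcup\ \bigsqcup_{x\in X}P^x ,
\]
with base point $(\bot,1)$. Its letters are those of the $P^x$, each acting on its own copy, and the following:
\[
\begin{array}{ll}
e_x\colon&(v,\epsilon)\mapsto(t_v+\epsilon\alpha_v,\ b_x)\in P^x,\\[2pt]
o_x\colon&(t_{v'}+\epsilon\alpha_{v'},\ b_x)\mapsto(v,\epsilon),\\[2pt]
\mu\colon&(\top,0),(\top,1)\mapsto(\top,0),\\[2pt]
\theta\colon&(v,\epsilon)\mapsto(v,\epsilon).
\end{array}
\]
They are undefined elsewhere. On $P_{j+1}(m)=\Z_m\times B$, the letter $\theta$ adds $1$ to the first coordinate at the point $(\bot,1)$. No other transition changes the first coordinate. The automaton is strongly connected, even without $\mu$.

Write $E=\Z_m\times V\times\{0,1\}$. A \emph{cell} is either $E$ or the product of $\Z_m$ with a fiber of some $P^x$. Every letter maps each cell into a cell. The image of a word containing one of $e_x,o_x,\mu,\theta$ lies in a single cell.

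\subsection{The Lower Bound}

\begin{proposition}\label{prop:lower}
If $\cH$ has no solution of complexity less than $j$, then every $P_j(m)$ is $j$-opaque.
\end{proposition}

\begin{proof}
For $j=0$, take for $u$ the only letter and for $w$ a high power of it. Now suppose that $\cH$ has no solution of complexity at most $j$. By induction each $P^x$ is $j$-opaque. We verify the hypothesis of Lemma~\ref{lem:opaque} for $P_{j+1}(m)$.

Take a non-empty invariant flow over $R$, where $Rc\leqslant j$. Choose loops $w_x$ and $u_x$ of $P^x$, with $u_x$ of value $1$, such that $w_xu_x$ and $w_x$ act equally on $R$. Put $\bar x=e_xw_xo_x$.

Suppose that $Y_r$ meets $E$, and let $s=re_xw_x$. Then $Y_s$ meets the cell $\Z_m\times\Z_{n_x}\times\{b_x\}$. The word $u_x$ fixes $s$ and translates the second coordinate of this cell by $1$. By (F1), (F2) and invariance, $Y_s$ contains the whole cell, and $\sim_s$ is invariant on it under all translations. So $\sim_s$ is congruence modulo a subgroup there. Since $m$ and $n_x$ are coprime, this subgroup is a product $\Lambda_0\times\Lambda$ with $\Lambda_0\leqslant\Z_m$ and $\Lambda\leqslant\Z_{n_x}$. In particular $E\subseteq Y_{r\bar x}$.

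Thus $R'=\{r:E\subseteq Y_r\}$ is non-empty, and it is closed under $\theta$ and the words $\bar x$. For $r\in R'$ and $h\in\Z_m$, condition (F2) gives
\begin{equation}\label{eq:read}
\begin{aligned}
(0,v,0)\sim_r(h,v,1)&\iff h\in\Lambda_0\text{ and }\alpha_v\in\Lambda,\\
(0,v,0)\sim_{r\bar x}(h,v,1)&\iff h\in\Lambda_0\text{ and }\alpha_{v'}\in\Lambda,
\end{aligned}
\end{equation}
where $\Lambda_0$ and $\Lambda$ depend on $r$ and $x$.

For $r\in R'$ put $f(r)=\{v:(0,v,0)\sim_r(0,v,1)\}$. By \eqref{eq:read}, $f(r)\cup f(r\bar x)'=\Lambda^\sharp$, which is a model of $C_x$. The letter $\mu$ identifies $(0,\top,0)$ and $(0,\top,1)$, so $\top\in f(r)$ by (F2). The words $\bar x$ make $R'$ a complete automaton over $X$ of complexity at most $j$. It cannot be a solution, so $\bot\in f(r)$ for some $r\in R'$.

Applying $\theta$ gives $(0,\bot,0)\sim_{r\theta}(1,\bot,1)$. By \eqref{eq:read} for $r\theta$ and any $x$, the corresponding group $\Lambda_0$ contains $1$. Applying $o_x$, we obtain $(0,\bot,1)\sim_{r\theta\bar x}(1,\bot,1)$, as required.
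\end{proof}

\subsection{The Upper Bounds}

Call a flow on a $\Z_m$-automaton \emph{good} if it is non-empty and invariant, it is over an aperiodic automaton, and distinct states of one fiber are never equivalent.

\begin{proposition}\label{prop:one}
If $\cH$ has an aperiodic solution, then every $P_j(m)$ has a good flow and has complexity $1$.
\end{proposition}

\begin{proof}
Each $P_j(m)$ has a letter that permutes a fiber non-trivially, so its complexity is at least $1$. The automaton $P_0(m)$ is a group, and it has a good flow over one state with the equality relation.

For the inductive step, take a good flow on each $P^x$, over an automaton $R_x$. Choose $r_x\in R_x$ whose set contains the fiber over $b_x$.

\emph{Constructing flows.} Suppose we are given a complete aperiodic automaton $Q$ over $X$, labels $f(q)\subseteq V\setminus\{\bot\}$, and subgroups $\Lambda(q,x)\leqslant\Gamma_x$ with
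\[
\Lambda(q,x)^\sharp=f(q)\cup f(qx)'.
\]
Let $R$ have as its states the elements $q\in Q$, the triples $(q,x,r)$ with $r\in R_x$, and a sink. Put
\[
qe_x=(q,x,r_x),\qquad (q,x,r)a=(q,x,ra),\qquad (q,x,r)o_x=qx,\qquad q\mu=q\theta=q,
\]
where $a$ is a letter of $P^x$. All other transitions go to the sink.

The automaton $R$ is aperiodic. Suppose that a word permutes some states in a non-trivial cycle. It cannot consist of letters of one $P^x$, because $R_x$ is aperiodic. So a cyclic conjugate of it permutes states of $Q$ in such a cycle. That conjugate acts on $Q$ as a word over $X$ does, a contradiction.

At the sink the set is empty. At $q$ the set is $E$. Its classes are the pairs $\{(g,v,0),(g,v,1)\}$ with $v\in f(q)$, and singletons otherwise. At $(q,x,r)$ the set is $\Z_m\times Y_r$, and
\[
(g,y)\sim(g',y')\iff g=g'\text{ and }y\sim_r\kappa+y'\text{ for some }\kappa\in\Lambda(q,x).
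\]
This is an equivalence relation because $\sim_r$ is invariant. Condition (F1) is clear. We check (F2).
\begin{itemize}
\item For the letters of $P^x$ it is inherited from the flow on $P^x$, since they commute with translations.
\item Over $b_x$ the new relation is congruence modulo $\{0\}\times\Lambda(q,x)$, because the flow on $P^x$ is good. Now $t_a+\epsilon\alpha_a$ and $t_b+\epsilon'\alpha_b$ are congruent modulo $\Lambda(q,x)$ exactly when $a=b$ and either $\epsilon=\epsilon'$ or $a\in\Lambda(q,x)^\sharp$. This gives (F2) for $e_x$ and $o_x$.
\item For $\theta$ it holds because $\bot\notin f(q)$, so that $\theta$ moves only singleton classes, permuting them.
\item For $\mu$ it holds provided that $\top\in f(q)$ for all $q$.
\end{itemize}

We use this construction twice. An aperiodic solution of $\cH$, with subgroups from Lemma~\ref{lem:subgroups}, gives a good flow on $P_{j+1}(m)$. The one-state automaton with $f=\emptyset$ and $\Lambda(q,x)=\{0\}$ gives a flow for all letters except $\mu$. In this second flow, distinct states of one cell are never equivalent.

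\emph{The complexity.} Let $\psi_1$ and $\psi_2$ be the morphisms that Lemma~\ref{lem:flow} attaches to the two flows. Let $\chi_x$ be the transition morphism of $P^x$, extended by sending the other letters to $1$. The product of all these morphisms has an image of complexity at most $1$. Let $u$ be idempotent under each of them, and let $y$ be periodic for $u$. Both $y$ and $yu$ lie in the image of $u$. We show that they are equal.
\begin{itemize}
\item If $u$ contains $\mu$, its image lies in one fiber. The states $y$ and $yu$ are equivalent in the first flow, so they are equal.
\item If $u$ does not contain $\mu$ but contains one of $e_x,o_x,\theta$, its image lies in one cell. The states $y$ and $yu$ are equivalent in the second flow, so they are equal.
\item Otherwise $u$ consists of letters of one $P^x$, since $yu$ is defined. As $\chi_x(u)$ is idempotent, $yu=y$.
\end{itemize}
By Lemma~\ref{lem:crit}, the complexity of $P_{j+1}(m)$ is at most $1$.
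\end{proof}

\begin{proposition}\label{prop:upper}
For every $\cH$, the base of $P_j(m)$ has complexity at most $j$, and $P_j(m)$ has complexity at most $j+1$.
\end{proposition}

\begin{proof}
The fibers, with the equality relation, form a flow on $P_j(m)$ over its completed base. So the second statement follows from the first by Lemmas~\ref{lem:flow} and~\ref{lem:crit}. The first is trivial for $j=0$.

Assume it for $j$. Let $B$ be the base of $P_{j+1}(m)$, and let $\bar B$ be the automaton induced on the cells. A word containing one of $e_x,o_x,\mu,\theta$ has at most one state in its image in $\bar B$. Any other word with a periodic state acts as it does on the base of one $P^x$. Applying Lemma~\ref{lem:crit} to the product of the transition morphisms of these bases gives $\bar Bc\leqslant j$.

Every letter except $\mu$ is injective on the projection of each cell to $B$. For these letters, the projections with the equality relation form a flow on $B$ over the completion of $\bar B$. A word containing $\mu$ has at most one state in its image in $B$. Lemmas~\ref{lem:flow} and~\ref{lem:crit} now give $Bc\leqslant j+1$.
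\end{proof}

\subsection{Completion of the Proof}

The automaton $P=P_j(2)$ is computable from $\cH$ and $j$. If $\cH$ has an aperiodic solution, then $Pc=1$ by Proposition~\ref{prop:one}. If $\cH$ has no solution of complexity less than $j$, then $Pc>j$ by Proposition~\ref{prop:lower}, and so $Pc=j+1$ by Proposition~\ref{prop:upper}. This proves Theorem~\ref{thm:real}. Together with Theorem~\ref{thm:horn}, it proves Theorem~\ref{thm:main}. \qed

\end{document}
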